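# Sharp global bounds for KdV and modified KdV with non-decaying data, and global quasi-periodic solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve KdV and both modified KdV equations globally for all real bounded data of Hölder regularity $s>3/2$. No a priori $L^\infty$ bound holds for $s\le 3/2$. For $s>3/2$ we find the optimal growth exponent of the supremum norm for each equation. Quasi-periodicity and exponential decay of the Fourier coefficients persist for all time, with no smallness or Diophantine condition.

## 1. Introduction

Damanik, Li and Xu [DLX] studied
$$u_t+u_{xxx}+u^{\mathfrak p-1}u_x=0,\qquad u(0,x)=\sum_{n\in\mathbb Z^\nu}c(n)e^{i(n\cdot\omega)x},\qquad |c(n)|\le Ce^{-\kappa|n|}, \tag{1.1}$$
with $\omega$ rationally independent. They proved short-time existence and uniqueness in this class and left the global problem open.

We treat $\mathfrak p=2,3$. After multiplying the unknown by a constant, the equations are
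$$q_t+q_{xxx}=6qq_x\quad(\mathrm{KdV}),\qquad u_t+u_{xxx}+6\sigma u^2u_x=0\quad(\mathrm{mKdV}).$$
The focusing case $\sigma=1$ describes real solutions of (1.1), and the defocusing case $\sigma=-1$ purely imaginary ones. All data and solutions of KdV and mKdV below are real.

For $s=k-1+\alpha$ with $k\ge1$ an integer and $0<\alpha\le1$, let $C^s$ be the space of functions on $\mathbb R$ with bounded derivatives up to order $k-1$, the last being $\alpha$-Hölder.

### Previous results

*Local theory.* Rougher quasi-periodic data were treated by Tsugawa [T], Papenburg [P] and Schippa [S]. Zhao [Zh] proved local well-posedness in spaces containing $C^s$ for $s>5/2$.

*Global theory under spectral hypotheses.* Small analytic data with Diophantine frequencies were treated for KdV in [DG, BDGL]. See [LL] for defocusing mKdV.

*Global theory for smooth data.* Kotani's construction [Ko], with Zhang's Weyl asymptotics [Z], gives global classical KdV solutions for data in $W^{5,\infty}$. Kotani, Wang, Xu and Zhang [KWXZ] construct global flows for both NLS hierarchies; at the order of mKdV their sufficient condition is $W^{7,\infty}$. For cubic NLS they also prove preservation of almost periodicity and finite-time bounds. These bounds come from compactness and give no growth law. Klaus [Kl] proved global well-posedness of defocusing cubic NLS in $M^{\infty,1}$.

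*Uniqueness.* Chapouto, Killip and Vişan [CKV] proved that two bounded, weak-$*$ continuous distributional solutions of KdV that agree at one time coincide. They also showed that rough solutions can lose almost periodicity.

### New results

Put
$$\mathsf e=\frac2{2s+1}\ \text{ for KdV},\qquad \mathsf e=\frac1{2s-1}\ \text{ for defocusing mKdV},\qquad \mathsf e=1\ \text{ for focusing mKdV}.$$

**Theorem 1.** Let $s>3/2$. For each of the three equations, every $u_0\in C^s$ generates a continuous distributional solution $u$ on $\mathbb R^2$ with the following properties.

(a) If $\|u_0\|_{C^s}\le A$ and $T\ge1$, then $\sup_{|t|\le T}\|u(t)\|_\infty\le C(s,A)\,T^{\mathsf e}$.

(b) On bounded subsets of $C^s$, the map $u_0\mapsto u$ is continuous for locally uniform convergence. It is the unique such extension of the flow on Schwartz functions.

(c) For KdV, $u$ is the only solution bounded on finite time strips. For mKdV with $s>5/2$, both $u$ and $u_x$ are bounded on finite time strips, and $u$ is the only such solution. If all derivatives of $u_0$ are bounded, so are those of $u$ on finite time strips.

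(d) If $u_0$ is almost periodic, so is $u(t)$. If $u_0(x)=U_0(\omega x)$ with $U_0\in C(\mathbb T^\nu)$, then $u(t,x)=U(t,\omega x)$ with $U$ continuous.

**Theorem 2.** For $A>0$ and $T\ge1$, let $\mathcal G(T)$ be the supremum of $\|u(T)\|_\infty$ over Schwartz data with $\|u_0\|_{C^s}\le A$.

(a) If $s\le3/2$, then $\mathcal G(T)=\infty$ for all three equations.

(b) If $s>3/2$ and $T$ is large, then $\mathcal G(T)\ge cT^{\mathsf e}$ for KdV and defocusing mKdV, and $\mathcal G(T)\ge cT/\log T$ for focusing mKdV.

The same holds for trigonometric polynomial data with frequencies in $\omega\cdot\mathbb Z^\nu$, for any rationally independent $\omega$ with $\nu\ge2$.

**Theorem 3.** Let $u_0$ be a real datum as in (1.1), of any size. For each of the three equations, $u(t,x)=\sum_nc(t,n)e^{i(n\cdot\omega)x}$ for all $t\in\mathbb R$. For every $T$ there are $C_T,\kappa_T>0$ such that $|c(t,n)|\le C_Te^{-\kappa_T|n|}$ for $|t|\le T$.

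Thus the five or seven derivatives needed previously are replaced by the exact threshold for $L^\infty$ bounds, and the growth exponents are optimal. Theorem 3 makes the theorem of [DLX] global for real data when $\mathfrak p=2,3$. The method uses integrability, and we claim nothing for $\mathfrak p\ge4$.

**Method and credit.** We estimate a local reflection coefficient on curves approaching the spectral axis. Such curves appear in [Ko, Z, KWXZ]. The density $\rho$ below appears in [Kl] for NLS, and microscopic conservation laws of this kind are central to [KV]. The defocusing trace formula is a variant of those in [GS]. The sharp results come from three further ingredients:

- a nonlinear Plancherel estimate for bounded data (Lemma 4);
- a second-order flux cancellation (Lemma 5);
- a subharmonicity argument in the focusing case (Proposition 8).

## 2. Weyl functions

In Sections 2–5, $u$ is a Schwartz solution of mKdV with $\|u(0)\|_{C^s}\le A$, where $s>3/2$ and $A\ge1$. Such solutions are global. We take $|t|\le T$ with $T\ge1$, and $M\ge1$ is a bound for $|u|$ on this strip. Implicit constants depend only on $s$ and $A$ unless stated otherwise. We write
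$$z=\eta+i\xi,\qquad [f]=f(t,x)-f(0,x),\qquad \int_Nf=\int_{N\le|\xi|\le2N}f(\eta+i\xi)\,d\xi .$$

The Lax pair [AKNS] is $\psi_x=X\psi$, $\psi_t=Z\psi$, where
$$X=\begin{pmatrix}z&u\\-\sigma u&-z\end{pmatrix},\qquad Z=\begin{pmatrix}-4z^3-2\sigma zu^2&B(z)\\-\sigma B(-z)&4z^3+2\sigma zu^2\end{pmatrix},$$
and $B(z)=-4z^2u-2zu_x-u_{xx}-2\sigma u^3$.

Let $\theta=zx-4z^3t$. For $\eta\ge0$ there are Jost solutions of both equations with $e^{-\theta}\psi^-\to(1,0)$ as $x\to-\infty$ and $e^{\theta}\psi^+\to(0,1)$ as $x\to+\infty$. They are holomorphic for $\eta>0$. The normalized solutions have full asymptotic expansions in $1/z$, uniformly in $\eta\ge0$. We never need these expansions to be uniform in $u$. The determinant of $\Psi=(\psi^-,\psi^+)$ is independent of $(t,x)$.

Replacing $u$ by $\sigma u(-t,-x)$ and exchanging components interchanges $\psi^-$ and $\psi^+$. We therefore state definitions and estimates for $\psi=\psi^-$, and mark their mirror images by a subscript $+$.

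The ratio $m=m_-=\psi_2/\psi_1$ satisfies
$$m_x=-2zm-u(\sigma+m^2). \tag{2.1}$$
Its mirror image is $m_+=\psi^+_1/\psi^+_2$. We have
$$m_-\sim\sum_{l\ge1}\mu_lz^{-l},\qquad m_+\sim-\sigma\sum_{l\ge1}\mu_l(-z)^{-l}, \tag{2.2}$$
where $\mu_1=-\sigma u/2$ and $2\mu_{l+1}=-\mu_l'-u\sum_{a+b=l}\mu_a\mu_b$.

From (2.1), $|m|_x\le-2\eta|m|+M(1+\sigma|m|^2)$ while $|m|\le1$. Hence
$$|m|\le\frac M\eta\quad(\eta\ge2M),\qquad\qquad |m|<1,\quad \frac{|m|}{1-|m|^2}\le\frac M{2\eta}\quad(\sigma=-1,\ \eta>0). \tag{2.3}$$
At $t=0$ these hold with $A$ in place of $M$.

For $\eta>0$ define
$$W=|\psi_1|^2+\sigma|\psi_2|^2,\qquad \rho=\frac{|\psi_2|^2}W,\qquad n=n_1+in_2=\frac{\bar\psi_1\psi_2}W,\qquad n_3=1-2\sigma\rho,$$
$$\Phi=-\frac{\sigma}{4\eta}\,(\log W-2\operatorname{Re}\theta).$$
Then $|n|^2=\rho(1-\sigma\rho)$. If $\sigma=1$, then $\rho\le1$. If $\sigma=-1$, then $\rho\le|n|\le M/2\eta$.

Since $B(z)-B(-\bar z)=-16i\eta\xi u-4\eta u_x$, the Lax pair gives
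$$\Phi_x=\rho,\qquad \Phi_t=(12\xi^2-4\eta^2)\rho+u^2n_3-8\sigma\xi un_2+2\sigma u_xn_1, \tag{2.4}$$
$$\partial_xn_1=2\xi n_2-\sigma un_3-2\eta n_3n_1. \tag{2.5}$$
For $\xi\neq0$ we also use
$$v=\frac{\sigma u}{2\xi},\qquad \Theta=\frac{|\psi_2-iv\psi_1|^2}{W}=\rho-2vn_2+v^2(1-\sigma\rho).$$

Finally, define the local reflection coefficient $r$ and a nonnegative quantity $w$ by
$$r=\frac{m_-+\sigma\bar m_+}{1-m_-m_+},\qquad w=\sigma\log(1+\sigma|r|^2)=\sigma\log\frac{W_-W_+}{|\det\Psi|^2}.$$
Thus $[w]=-4\eta[\Phi_-+\Phi_+]$. Put $w_*=w$ if $\sigma=1$, and $w_*=|r|^2$ if $\sigma=-1$. In the latter case $|r|^2\le\min(1,w)\le2|r|^2$. In both cases,
$$w_*(t,x)\le2|r(0,x)|^2+4\eta\,|[\Phi_-+\Phi_+]|. \tag{2.6}$$

## 3. A nonlinear Plancherel estimate

Call $(N,\eta)$ *admissible* if $N\ge N_0$, $0<\eta\le N$, and, when $\sigma=1$, also $\eta\ge KN^{-s}$. Here $N_0\ge 2A$ and $K$ are large constants depending on $s,A$.

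**Lemma 4.** Let $t=0$ and let $(N,\eta)$ be admissible. For $N\le|\xi|\le2N$ we have $|m_\pm|\lesssim N^{-1}+N^{-s}/\eta$, and $|m_\pm|\le\frac12$ if $\sigma=1$. For all $x$ and $L>0$,
$$\int_N|r|^2\lesssim\frac{N^{-2s}}\eta+\frac{\eta^2}{N^3},\qquad \int_N|m_\pm|^2\lesssim\frac{N^{-2s}}\eta+\frac1N, \tag{3.1}$$
$$\eta\int_N\int_{x-L}^{x+L}\rho\,dy\lesssim N^{-2s}\Big(\frac1\eta+L\Big)+\frac{\eta L}N. \tag{3.2}$$
If $\eta\le1$, then (3.2) also holds for $\Theta$, with last term $\eta L/N^3$.

*Proof.* Put $\delta=N^{-s}$ and write $s=k-1+\alpha$, so $k\ge2$. We work in the region $\eta\le\eta':=\operatorname{Re}z\le3N$, $N/2\le|\operatorname{Im}z|\le3N$.

*Step 1: an approximate solution.* The coefficients $\mu_1,\dots,\mu_k$ are bounded, and $\mu_k$ is bounded in $C^\alpha$. Let $\tilde\mu_k$ be its average over $[x-1/N,x+1/N]$. Then $|\tilde\mu_k-\mu_k|\lesssim N^{-\alpha}$ and $|\tilde\mu_k'|\lesssim N^{1-\alpha}$. Set
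$$\mu=\sum_{l<k}\mu_lz^{-l}+\tilde\mu_kz^{-k},\qquad f=\mu_x+2z\mu+u(\sigma+\mu^2).$$
For $|z|\asymp N$ we have $\mu=O(1/N)$ and
$$f=2(\tilde\mu_k-\mu_k)z^{1-k}+\tilde\mu_k'z^{-k}+O(N^{-k})=O(\delta).$$

Write $\check h(z)=h(-z)$, and put
$$b=\frac{m-\mu}{1+\sigma\check\mu m},\qquad g=\frac f{1+\sigma\mu\check\mu},\qquad 2\zeta=2z+u(\mu-\check\mu)+\sigma(\mu\check g-\check\mu g).$$
From (2.1),
$$(m-\mu)_x=-(2z+u(m+\mu))(m-\mu)-f,$$
$$(1+\sigma\check\mu m)_x=-u(m+\check\mu)(1+\sigma\check\mu m)+\sigma m\check f.$$
Together these give
$$b_x=-2\zeta b-g-\sigma\check gb^2. \tag{3.3}$$
The functions $\mu,g,\zeta$ are rational in $z$ with real coefficients, and $\zeta$ is odd. Since $|\bar z+z|=2\eta'$, Cauchy's estimates give
$$|\bar\mu-\check\mu|\lesssim\frac{\eta'}{N^2},\qquad |\bar g-\check g|\lesssim\frac{\eta'\delta}N,\qquad \operatorname{Re}\zeta=\eta'(1+O(N^{-2})).$$

*Step 2: pointwise bounds.* We have $b\to0$ as $x\to-\infty$, and $|b|_x\le-\eta'|b|+C\delta$ while $|b|\le1$. If $\sigma=1$ and $K$ is large, this gives $|b|\le\frac14$.

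If $\sigma=-1$, then
$$|1-\check\mu m|^2(1-|b|^2)=(1-|\mu|^2)(1-|m|^2)+O(\eta'/N^2),$$
and $1-|m|^2\gtrsim\min(1,\eta')$ by (2.3). So for both signs,
$$|b|<1,\qquad |m-\mu|\lesssim|b|\lesssim\delta/\eta',\qquad 1+\sigma|m|^2\asymp1+\sigma|b|^2. \tag{3.4}$$
This proves the pointwise assertions.

*Step 3: the mean square bound.* Let $E=\sigma\log(1+\sigma|b|^2)$ and $\varrho=|b|^2/(1+\sigma|b|^2)$. Then $\frac12|b|^2\le E\le2\varrho$. By (3.3),
$$E_x=-4\varrho\operatorname{Re}\zeta-2\operatorname{Re}(\check gb)-\frac{2\operatorname{Re}((\bar g-\check g)b)}{1+\sigma|b|^2}.$$
On $\operatorname{Re}z=\eta$ the last term is $O(\eta\delta N^{-1}(\sqrt\varrho+\varrho))$. Therefore
$$E_x+\eta E+\eta\varrho\le-2\operatorname{Re}(\check gb)+C\eta\delta^2N^{-2}.$$
Integrating in $x$, we obtain on that line
$$0\le E(x)+\eta\int_{-\infty}^xe^{-\eta(x-y)}\varrho\,dy\le\operatorname{Re}H(z)+C\delta^2N^{-2}, \tag{3.5}$$
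where
$$H(z)=-2\int_{-\infty}^xe^{-\eta(x-y)}\check g(y,z)\,b(y,z)\,dy .$$
With $\eta$ held fixed, $H$ is holomorphic in our region, and $|H|\lesssim\delta^2/(\eta\eta')$.

Let $z_1=\eta+iN/2$ and $z_2=\eta+3iN$. The polynomial $(z-z_1)(z-z_2)$ is nonnegative on the segment $[z_1,z_2]$, and is $\gtrsim N^2$ on the part $N\le\xi\le2N$. Multiply (3.5) by it and integrate over the segment.

Move the integral of $H$ to the other two sides of the right isosceles triangle with this hypotenuse. There the polynomial is $O(N\eta')$, so the integral is $O(N^2\delta^2/\eta)$. Negative $\xi$ are treated in the same way. Thus
$$\int_N\Big(|b(x)|^2+\eta\int_{x-1/\eta}^x\varrho\,dy\Big)\lesssim\frac{\delta^2}\eta. \tag{3.6}$$

By (3.4), $\rho\lesssim\varrho+N^{-2}$. If $\eta\le1$, then $\mu-iv=O(N^{-2})$, so $\Theta\lesssim\varrho+N^{-4}$. Covering $[x-L,x+L]$ by intervals of length $1/\eta$ gives (3.2) and its analogue for $\Theta$.

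The mirror image of $\mu$ is $-\sigma\check\mu$, so $|r|\lesssim|b_-|+|b_+|+\eta/N^2$. Indeed, the denominator of $r$ is bounded below when $|b_\pm|\le\frac14$, and otherwise $\sigma=-1$ and $|r|\le1$. Now (3.6) gives (3.1). ∎

## 4. Flux estimates

Let $\mathcal M=\int_{-\infty}^xu^2$, $J=[\mathcal M]$, and $J_*=\sup_{|t|\le T,\,x}|J|<\infty$. The local mass law is
$$\mathcal M_t=3u_x^2-(u^2)_{xx}-3\sigma u^4. \tag{4.1}$$

For $\ell\ge1$ let $\chi(x)=(\pi\ell)^{-1}\operatorname{sech}(x/\ell)$, and write $f^\sharp=\chi*f$ for convolution in $x$. Then $|\chi'|,|\chi''|\le\chi/\ell$. For $f\ge0$ we have $f^\sharp(x+y)\le e^{|y|/\ell}f^\sharp(x)$. Since $\Phi_x=\rho\ge0$, it follows that
$$|\Phi-\Phi^\sharp|(x)\lesssim\ell\rho^\sharp(x)\lesssim\Phi^\sharp(x+\ell)-\Phi^\sharp(x). \tag{4.2}$$

**Lemma 5.** (i) Let $\eta>0$ and $\ell\ge1$. Put $(V,Q)=(C\langle z\rangle^2,\ \sup(u^2)^\sharp)$ if $\sigma=1$, and $(V,Q)=(C(|z|^2+M^2),\ M^2)$ if $\sigma=-1$. Then
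$$|[\Phi]|\lesssim\int_{|y-x|\le VT+\ell}\rho^\sharp(0,y)\,dy+TQ.$$
For $\sigma=1$ this holds for every nonzero solution $\psi$ of the Lax pair.

(ii) Let $\ell=1$, $0<\eta\le1$ and $|\xi|\ge C_0M$, with $C_0$ large. If $\sigma=-1$, assume also $|u_x|\le M^2$. Then
$$\Big|[\Phi]-\frac J{4\xi^2}\Big|\lesssim\int_{|y-x|\le C\xi^2T}\Theta^\sharp(0,y)\,dy+\frac{\mathcal S}{\xi^2},$$
where $\mathcal S=TM^4$ if $\sigma=-1$, and $\mathcal S=(TM^4+J_*)\log(|\xi|T)$ if $\sigma=1$.

*Proof.* (i) By (2.4) and (2.5),
$$\Phi_t=(12\xi^2-4\eta^2)\rho+3u^2n_3-12\sigma\xi un_2+4\sigma\eta un_3n_1+(2\sigma un_1)_x.$$
For $\sigma=1$, use $|n|\le\sqrt\rho$ and $|n_3|\le1$. For $\sigma=-1$, use $|n|\le\sqrt\rho+\rho$ and $\eta|n|\le M$. In both cases
$$|\Phi^\sharp_t|\le V\Phi^\sharp_x+CQ .$$
Integrate along the two lines through $(t,x)$ with velocities $\pm V$. This places $\Phi^\sharp(t,x)$ between $\Phi^\sharp(0,x-V|t|)-CTQ$ and $\Phi^\sharp(0,x+V|t|)+CTQ$. Apply this at $x$ and $x+\ell$, and use (4.2).

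(ii) Put $F=\Phi-\mathcal M/4\xi^2$, $p=n_2-vn_3$, and $R=2vp-3\sigma v^2\rho$. Substitution in (2.4), (2.5) and (4.1) gives the exact identities
$$F_x=\Theta+R,\qquad 2\xi vp=(vn_1)_x-v_xn_1+2\eta vn_3n_1,$$
$$F_t=12\xi^2\Theta+4\xi^2R+4\xi v_xn_1-4\eta^2\rho-\frac{3u_x^2-(u^2)_{xx}-3\sigma u^4}{4\xi^2}.$$

Since $|v|$ is small, $\rho\le3\Theta+3v^2$. Also $n_1^2\le\Theta(1-\sigma\rho)$. Hence $|n_1|\le\sqrt\Theta$ if $\sigma=1$, and $|n_1|\lesssim\sqrt\Theta+\Theta$ if $\sigma=-1$. In both cases $\eta|n_3|\le2M$.

Let $\mathcal E=(M^4+u_x^2)/\xi^4$. Placing the derivative in $(vn_1)_x$ on $\chi$, we find for large $C_0$
$$|R^\sharp|\le C\xi^{-2}\big((M^2+|u_x|)|n_1|+M^2\rho\big)^\sharp\le\tfrac12\Theta^\sharp+C\mathcal E^\sharp.$$
The same bounds give $|F_t^\sharp|\lesssim\xi^2(\Theta^\sharp+\mathcal E^\sharp)$. So for $V_1=C\xi^2$ and every $V\in[V_1,2V_1]$,
$$|F^\sharp_t|\le VF^\sharp_x+C\xi^2\mathcal E^\sharp .$$

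Take $t>0$; negative times are handled identically. Integrating along lines as before, and using $|u_x(0)|\le A$, we get
$$|[F^\sharp]|\lesssim\int_{|y-x|\le2V_1T}\Theta^\sharp(0,y)\,dy+\frac{TM^4}{\xi^2}+\xi^2\sum_\pm\int_0^t\mathcal E^\sharp\big(\tau,x\pm V(t-\tau)\big)\,d\tau.$$
If $\sigma=-1$, the last term is $O(TM^4/\xi^2)$.

If $\sigma=1$, average over $V\in[V_1,2V_1]$. Where $V_1(t-\tau)\le1$, the integrand is $\lesssim\mathcal E^\sharp(\tau,x)$. Elsewhere, $y=V(t-\tau)$ has density at most $2/y$ and lies in $[1,2V_1T]$. The averaged term is therefore
$$\lesssim\xi^2\log(|\xi|T)\,\sup_y\int_0^t\mathcal E^\sharp(\tau,y)\,d\tau .$$
By (4.1), $\int_0^t(u_x^2)^\sharp\,d\tau\lesssim J_*+TM^4$; this is Kato's local smoothing argument. This proves the claimed bound for $[F^\sharp]$.

Finally, $|\mathcal M-\mathcal M^\sharp|\lesssim M^2$. By (4.2),
$$|F-F^\sharp|(x)\lesssim|F^\sharp(x+1)-F^\sharp(x)|+M^2/\xi^2 .$$
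The bounds on $[F^\sharp]$ at $x$ and $x+1$, and on $F_x^\sharp$ at time zero, control this. ∎

By conservation of mass, the mirror image of $J$ is $-J$. The two terms $\pm J/4\xi^2$ therefore cancel in (2.6). Combining (2.6) with Lemmas 4 and 5, for admissible $(N,\eta)$ with $\eta\le1$, gives
$$\int_Nw_*\lesssim N^{-2s}\big(\eta^{-1}+(N^2+M^2)T\big)+\eta TM^2N. \tag{4.3}$$
Under the hypotheses of Lemma 5(ii), with $\mathcal S$ evaluated at $|\xi|=N$, we also have
$$\int_Nw_*\lesssim N^{-2s}\big(\eta^{-1}+N^2T\big)+\eta\,\mathcal S/N. \tag{4.4}$$

## 5. A priori bounds

Let $\gamma(\xi)=\gamma_0\langle\xi\rangle^{-a}$ with $a>1$. Define
$$\Omega=\{\eta\ge\gamma(\xi)\},\qquad \mathcal I(f)=\int_1^2\!\!\int_{\mathbb R}f(\lambda\gamma(\xi)+i\xi)\,d\xi\,d\lambda .$$
For $f\ge0$, Fubini's theorem bounds the part of $\mathcal I(f)$ with $N\le|\xi|\le2N$ by $C_a\sup\int_Nf$. The supremum is over $\gamma(2N)\le\eta\le2\gamma(N)$.

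For $\sigma=-1$ we take $\gamma_0\le1$. For $\sigma=1$ we take $a\le s$, and choose $\gamma_0=\gamma_0(s,A)$ so large that $\gamma\ge2A$ on $|\xi|\le N_0$ and $\gamma(2N)\ge KN^{-s}$ for $N\ge N_0$. In the focusing case, (2.3) and Lemma 4 then give $|m_\pm(0,x,z)|\le\frac12$ on $\Omega$. In particular, $\det\Psi\ne0$ there.

### Two tools from complex analysis

For $j\ge0$ let $\iota=i^{j-1}$, and define
$$h_j=\bar\iota\log\frac{(1+\iota m_-)(1+\bar\iota m_+)}{1-m_-m_+}\quad(\sigma=-1),\qquad h_j=\frac{m_-+(-1)^jm_+}{1-m_-m_+}\quad(\sigma=1).$$
By (2.2), the real part of the coefficient of $z^{-j-1}$ in $h_j$ is
$$P_j=\pm2^{-j}\partial_x^ju+\text{a polynomial in lower derivatives}.$$
In particular $P_0=-\sigma u$, and $P_1=-(u_x+u^2)/2$ when $\sigma=-1$.

**Lemma 6.** The function $h_j$ is holomorphic on $\Omega$. It satisfies $|h_j|\lesssim\log(2+M/\eta)$ if $\sigma=-1$, and $|h_j|\le1+2|r|$ if $\sigma=1$. If $a>j$, then
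$$\pi P_j=\int_1^2\!\!\int_{\mathbb R}\operatorname{Re}\big(z^jh_j(z)(1-i\lambda\gamma'(\xi))\big)\,d\xi\,d\lambda,\qquad z=\lambda\gamma(\xi)+i\xi. \tag{5.1}$$
The integrand is $O(|\xi|^j|r|+\gamma\langle\xi\rangle^{j-1}|h_j|)$.

*Proof.* For $\sigma=-1$, the argument of the logarithm is $2/(b_1+b_2)$, where
$$b_1=\frac{1-\iota m_-}{1+\iota m_-},\qquad b_2=\frac{1-\bar\iota m_+}{1+\bar\iota m_+}.$$
Both have positive real part. Moreover,
$$|r|=\frac{|b_1-\bar b_2|}{|b_1+b_2|}\ge|\sin\arg(b_1+b_2)|.$$
Hence $|\operatorname{Re}(i^jh_j)|\le\frac\pi2|r|$. The bound on $|h_j|$ follows from (2.3).

For $\sigma=1$, let $G=\Psi\operatorname{diag}(1,-1)\Psi^{-1}$. Then $2h_j=G_{21}-(-1)^jG_{12}$. In a suitable orthonormal basis beginning with the direction of $\psi^-$, the matrix $G$ equals $\left(\begin{smallmatrix}1&2|r|\\0&-1\end{smallmatrix}\right)$. So $\|G\|\le1+2|r|$ and $|\operatorname{Re}(i^jh_j)|\le\frac12\|G-G^*\|=|r|$.

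The bound on the integrand follows in both cases.

By (2.2), $r$ decays faster than any power on the imaginary axis. Hence the polynomial part of the expansion of $z^jh_j$ is purely imaginary on that axis. Integrate $z^jh_j\,dz/i$ over the part of the curve $\eta=\lambda\gamma(\xi)$ in $|z|\le R$, and deform it to the circular arc on the right. Completing the arc to a half-circle costs $O(R^{j-1-a})$. The polynomial part contributes nothing to the real part, and the $1/z$ term contributes $\pi P_j$. Let $R\to\infty$. ∎

**Lemma 7.** Let $f\ge0$ be continuous and subharmonic on $\Omega$, with $f=c\operatorname{Re}(1/z)+O(|z|^{-2})$ at infinity. Then $c\le C(\gamma_0,a)\,\mathcal I(f)$.

*Proof.* Take smooth $\vartheta_1,\vartheta_2\ge0$ as follows. The function $\vartheta_1$ vanishes near $(-\infty,1]$ and equals $1$ on $[2,\infty)$. The function $\vartheta_2$ has compact support and equals $1$ near $0$. Put $\phi=\eta\,\vartheta_1(\eta/\gamma)\,\vartheta_2(|z|/R)$. Subharmonicity gives $\int f\Delta\phi\ge0$.

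On $\gamma\le\eta\le2\gamma$ we have $|\Delta\phi|\le C/\gamma$, so this region contributes at most $C\,\mathcal I(f)$. As $R\to\infty$, the remaining contribution tends to
$$c\,\frac\pi2\int_0^\infty\big(y\vartheta_2''(y)+3\vartheta_2'(y)\big)\,dy=-\pi c.\qquad∎$$

### The main estimate

**Proposition 8.** On $|t|\le T$ the following hold.

(a) If $\sigma=-1$, $j\in\{0,1\}$ and $s>j+\frac32$, then $|\partial_x^ju|\lesssim T^{(j+1)/(2s-1)}$.

(b) If $\sigma=1$, then $|u|+J_*\lesssim T$.

(c) Suppose that $j\le1$ and $s>j+\frac32$, or that $j\ge2$ and $s\ge2j+3$. For either sign, $\partial_x^ju$ has a bound and a modulus of continuity in $x$ depending only on $s,A,T$.

*Proof of (a).* We treat $j=0$ first, then $j=1$. Let $M\ge1$ be the least number with $|\partial_x^iu|\le M^{i+1}$ on the strip for $0\le i\le j$. Set
$$a=s+\tfrac12-j,\qquad \gamma_0=M^{-1-j}T^{-1/2},\qquad \beta=T^{1/2}M^{1/2-s},\qquad d=s-j-\tfrac32>0.$$

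Fix $0<\epsilon<1$. Let $N\ge\max(N_0,\epsilon M)$ and $\eta\asymp\gamma(N)$. Use (4.4) if $j=1$ and $N\ge C_0M$, and (4.3) otherwise. Both give
$$\int_N|r|^2\lesssim_\epsilon N^{-2s}(\eta^{-1}+N^2T)+\eta TM^{2+2j}N^{1-2j}.$$
By Cauchy–Schwarz,
$$N^j\int_N|r|\lesssim_\epsilon M^{j+1}\Big(\beta^{1/2}(M/N)^{d/2}+\beta(M/N)^d\Big). \tag{5.2}$$
This is summable over dyadic $N$. At lower frequencies we use $|r|\le1$.

The error term in Lemma 6 has bounded integral. Indeed $M\le1/\gamma$, so $\gamma\log(2+M/\gamma)\lesssim\gamma^{1/2}$, and $a>2$. Using the case $j=0$ for the term $u^2$ in $P_1$, we obtain
$$M^{j+1}\le CT^{(j+1)/(2s-1)}+\big(C\epsilon+C_\epsilon(\beta^{1/2}+\beta)\big)M^{j+1}.$$
Fix $\epsilon$ small. Either the last term can be absorbed, or $\beta\gtrsim1$. Both alternatives give $M\lesssim T^{1/(2s-1)}$.

*Proof of (b).* We may assume $s<2$. Take $a=s$ and $M=\max(1,\sup|u|)$. At a fixed $(t,x)$, let $Y(z)$ be the matrix with columns
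$$Y_-=\frac{(e^{-\theta}\psi^-)(t,x)}{(e^{-\theta}\psi_1^-)(0,x)},\qquad Y_+=\frac{(e^{\theta}\psi^+)(t,x)}{(e^{\theta}\psi_2^+)(0,x)} .$$
It is holomorphic on $\Omega$. For large $z$ we have $\log(e^{-\theta}\psi_1^-)=\int_{-\infty}^xum_-$. Hence (2.2) gives
$$Y=I+\frac1{2z}\begin{pmatrix}-J&-u\\-u&J\end{pmatrix}+O(|z|^{-2}). \tag{5.3}$$
By the definition of $\Phi$,
$$|Y_\pm|^2=(1+|m_\pm(0,x)|^2)\,e^{-4\eta[\Phi_\pm]}.$$

We first bound $J_*$. Since $u^2=u(0)^2+J_x$, we have $(u^2)^\sharp\le A^2+J_*/\ell$. For large $N$ and $\eta\asymp N^{-s}$, Lemma 5(i) and (3.2) give
$$\eta\int_N|[\Phi_\pm]|\lesssim N^{1-s}(T+\ell+TJ_*/\ell). \tag{5.4}$$
For bounded $\xi$, use $\rho\le1$ instead of (3.2). Together with (3.1), this yields
$$\mathcal I(\log^+|Y_\pm|)\lesssim T+\ell+TJ_*/\ell.$$
The functions $\log^+|Y_\pm|$ are subharmonic. Lemma 7 and (5.3) give $J_*\le C(T+\ell+TJ_*/\ell)$. Choosing $\ell=2CT$ proves $J_*\lesssim T$.

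We now bound $u$. The normalized inner product of the two columns has squared modulus $1-e^{-w}$. Their Gram matrix therefore gives
$$\log^+\|Y\|\le\log^+|Y_-|+\log^+|Y_+|+\min(1,\sqrt w).$$
The left side is subharmonic. By (5.3), its coefficient at infinity is $\frac12\sqrt{J^2+u^2}$. Lemma 7 gives
$$|u(t,x)|\lesssim T+\mathcal I(\min(1,\sqrt w)).$$

Bounded frequencies contribute $O(1)$. For larger $N\le C_0M^2$, (2.6), (3.1) and (5.4) give $\int_N\sqrt w\lesssim T^{1/2}N^{1-s/2}$. For $N\ge C_0M^2$, (4.4) gives
$$\int_N\sqrt w\lesssim N^{(1-s)/2}+T^{1/2}N^{3/2-s}+T^{1/2}M^2N^{-s/2}\sqrt{\log(NT)}.$$
Summing over dyadic $N$,
$$M\lesssim T+T^{1/2}M^{2-s}\sqrt{\log(2MT)} .$$
If $M\ge T$, the last term is $\lesssim(TM)^{1/2}$, because $2-s<\frac12$. Hence $M\lesssim T$.

*Proof of (c).* Constants may now depend on $T$, and we take $M$ to be the bound just proved. It suffices to show that the tails of (5.1) tend to zero uniformly and, when $\sigma=1$, that $w$ is bounded on $\gamma\le\eta\le2\gamma$.

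Indeed, on bounded ranges of $\xi$ the function $h_j$ is then uniformly bounded and uniformly Lipschitz in $x$. For $\sigma=-1$ this follows from (2.1) and (2.3), and for $\sigma=1$ from $G_x=XG-GX$. So $P_j$ is uniformly bounded and equicontinuous, and induction on $j$ gives the claim. There are three cases.

*Case $\sigma=-1$, $j\le1$.* The tails are controlled by (5.2).

*Case $\sigma=1$, $j\le1$.* Take $a=s-\frac12$. For large $N$ and $\eta\asymp\gamma(N)$, (4.4) gives
$$\int_Nw\lesssim N^{-s-1/2}\log N+N^{2-2s}.$$
The function $w$ is subharmonic where $\det\Psi\ne0$. The submean inequality on discs of radius $\gamma/2$ gives $w\lesssim N^{-1}\log N+N^{3/2-s}\lesssim1$. For bounded $\xi$, Lemma 5(i) bounds $w$. Hence $|r|^2=e^w-1\lesssim w$, and
$$N^j\int_N|r|\lesssim N^{j+1/4-s/2}\sqrt{\log N}+N^{j+3/2-s}.$$
This is summable over dyadic $N$.

*Case $j\ge2$.* Take $a=s=2j+3$. Then (4.3) gives $\int_Nw_*\lesssim N^{-2j-2}$. For $\sigma=1$, Lemma 5(i) with $\rho\le1$ gives $w\lesssim1+\eta\langle\xi\rangle^2\lesssim1$. Thus $N^j\int_N|r|\lesssim N^{-1/2}$ for either sign. ∎

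## 6. Proof of Theorem 1

**Lemma 9.** Let $u_k,\tilde u_k$ be Schwartz solutions of mKdV with data bounded in $C^s$, $s>3/2$. Suppose they converge locally uniformly to $u,\tilde u$, with $u(0)=\tilde u(0)$. Then $u=\tilde u$.

*Proof.* Fix $(t,x)$, and let $M$ be a common bound on a strip containing this point. Constants may depend on $t$ and $M$, but not on $k$.

Let $\mathsf U(z)$ be the propagator of $\psi_t=Z\psi$ from $(0,x)$ to $(t,x)$. It is entire and has determinant $1$. With $S=\left(\begin{smallmatrix}0&1\\-\sigma&0\end{smallmatrix}\right)$, it satisfies $\mathsf U(-z)=S\mathsf U(z)S^{-1}$.

*The half-plane $\eta\ge2M$.* Here
$$\mathsf U=\mathsf N(t)\operatorname{diag}(d_-e^{-4z^3t},\,d_+e^{4z^3t})\,\mathsf N(0)^{-1},\qquad \mathsf N=\begin{pmatrix}1&m_+\\m_-&1\end{pmatrix}.$$
The functions $d_\pm$ are holomorphic, have no zeros, and tend to $1$ at infinity. Moreover $\log|d_\pm|=-2\sigma\eta[\Phi_\pm]+O(1)$.

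On the line $\eta=2M$, Lemma 4 gives $\rho(0)\lesssim\langle\xi\rangle^{-2}$. So $[\Phi_\pm]=O(1)$ there, by Lemma 5(i). The maximum principle bounds $|\log|d_\pm||$ on the whole half-plane, uniformly in $k$.

*The strip.* For $0<\eta\le2M+1$, Lemma 5(i) and $\eta\rho\lesssim1$ give $|[\log W]|\lesssim\langle\xi\rangle^2$. If $\sigma=1$, this holds for every solution $\psi$ and so bounds $\log\|\mathsf U\|$.

If $\sigma=-1$, we use $\mathsf U=\Psi(t)\Psi(0)^{-1}$, together with $|\psi^\pm|^2\le(1+M/\eta)W_\pm$ and $|\det\Psi|^2\ge W_-W_+$. In both cases
$$\log\|\mathsf U\|\lesssim\langle\xi\rangle^2+\log(2+1/\eta).$$
The symmetry and the submean inequality on unit discs give $\log\|\mathsf U\|\lesssim\langle\xi\rangle^2$ for $|\eta|\le2M$.

*Conclusion.* For $\eta\ge2M$, equation (2.1) has at most one solution on $\mathbb R$ bounded by $\frac12$. This is because a nonzero difference of two such solutions grows exponentially as $x\to-\infty$. Hence the functions $m_\pm$ converge, and their limits at a given time depend only on the limiting potential at that time. In particular $\mathsf N(0)=\tilde{\mathsf N}(0)$ in the limit.

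By Montel's theorem, a subsequence of $\mathsf U_k\tilde{\mathsf U}_k^{-1}$ converges to an entire function $\mathsf E$. For $\eta\ge2M$,
$$\mathsf E=\mathsf N(t)\,\mathsf D\,\tilde{\mathsf N}(t)^{-1},$$
with $\mathsf D$ diagonal and bounded. By symmetry, $\mathsf E$ is bounded for $|\eta|\ge2M$. Phragmén–Lindelöf in the strip and Liouville's theorem show that $\mathsf E$ is constant.

It is diagonal, since $\mathsf N,\tilde{\mathsf N}\to I$ as $\eta\to\infty$. It commutes with $S$ and has determinant $1$, so $\mathsf E=\pm I$. Thus $m_-=\tilde m_-$ at every $(t,x)$, and (2.1) gives $u=\tilde u$. ∎

**Existence for mKdV.** Approximate $u_0$ locally uniformly by Schwartz data of $C^s$ norm at most $CA$. By Proposition 8, the solutions are uniformly bounded and equicontinuous in $x$ on finite strips. Mollifying the equation in $x$ gives equicontinuity in $t$.

By Arzelà–Ascoli and Lemma 9, they converge to a solution that does not depend on the approximation. This gives (a), and a diagonal argument gives (b). The derivative bounds in (c) follow from Proposition 8(c). For $s>5/2$, the first $x$-derivatives also converge locally uniformly.

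**Uniqueness for mKdV.** Let $f$ be the difference of two solutions as in (c). Then $f_t+f_{xxx}+(bf)_x=0$, with $f,f_x,b,b_x$ bounded. For $\phi=\operatorname{sech}(x/L)$ with $L\ge1$, mollification justifies
$$\frac d{dt}\int\phi f^2=\int(\phi'''+\phi'b-\phi b_x)f^2-3\int\phi'f_x^2 .$$
Since $\int|\phi'|=2$, Gronwall's inequality bounds $\int\phi f^2$ uniformly in $L$. So $f\in L^\infty_tL^2_x$. The usual $L^2$ estimate, justified by Friedrichs' commutator lemma, gives $\|f(t)\|_2^2\le C\big|\int_0^t\|f\|_2^2\big|$. Hence $f=0$.

**KdV.** For $\lambda=\lambda(s,A)$ large, the contraction principle solves
$$v(x)=\int_0^\infty e^{-2\lambda y}(q_0-v^2)(x-y)\,dy \tag{6.1}$$
in the unit ball of $C^s$. The solution is also unique in the unit ball of $L^\infty$. By compactness, it depends continuously on $q_0$ for locally uniform convergence.

The function $u_0=\lambda+v$ satisfies $u_0'+u_0^2=q_0+\lambda^2$, and is bounded in $C^{s+1}$. Let $u$ be its defocusing mKdV evolution. The Miura and Galilean transformations, applied to the approximating solutions, show that
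$$q(t,x)=(u_x+u^2)(t,x-6\lambda^2t)-\lambda^2 \tag{6.2}$$
solves KdV. Proposition 8(a), with $s+1$ in place of $s$, gives $|q|\lesssim T^{2/(2s+1)}$. Uniqueness and agreement with the Schwartz flow follow from [CKV]. The other assertions in (b) and (c) are inherited from $u$.

**Almost periodicity.** A closed ball of $C^s$ is compact for locally uniform convergence, and the solution map commutes with translations. By (b), it is therefore uniformly continuous on that ball for the supremum norms on $\mathbb R$ and $[-T,T]\times\mathbb R$.

So for every $\epsilon>0$ there is $\delta>0$ such that every $\delta$-almost period of $u_0$ is an $\epsilon$-almost period of $u(t)$. In the quasi-periodic case, define $U(t,\vartheta)$ as the value at $(t,0)$ of the solution with datum $U_0(\vartheta+\omega x)$. These data are uniform limits of translates of $u_0$, so they lie in the same ball, and $U$ is continuous. ∎

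## 7. Proof of Theorem 3

It suffices to treat mKdV. For KdV, solve (6.1), with $\lambda$ large, in the Banach algebra with norm $\sum_n e^{\kappa|n|/2}|\hat v(n)|$, and use (6.2).

Let $D=\omega\cdot\nabla$, and consider
$$U_t+D^3U+6\sigma U^2DU=0\qquad\text{on }\mathbb T^\nu .$$
Since $D^3$ is skew-adjoint, the standard energy method gives a smooth local solution. It continues while one $H^k$ norm with $k>\nu/2+1$ stays bounded.

By Theorem 1(c), its restrictions to the lines $\vartheta+\omega x$ are the solutions constructed above. By Proposition 8, each $\|D^jU\|_\infty$ is bounded on bounded time intervals.

**Sobolev bounds.** Let $\Pi_N$ be the dyadic Littlewood–Paley projections of $-iD$. They are convolutions along the lines, so they are uniformly bounded on every $L^p(\mathbb T^\nu)$. Also $\|\Pi_NU\|_\infty\lesssim N^{-k-1}$. For $0<l<k$, the Gagliardo–Nirenberg inequality gives
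$$\|\nabla^lDU\|_{2k/l}\lesssim\sum_NN\,\|\Pi_NU\|_\infty^{1-l/k}\|U\|_{H^k}^{l/k}\lesssim\|U\|_{H^k}^{l/k}.$$
Likewise $\|\nabla^lU\|_{2k/l}\lesssim\|U\|_{H^k}^{l/k}$ for $0<l\le k$.

In the $H^k$ energy estimate, integrate $U^2D\nabla^kU$ by parts, and apply Hölder's inequality to the other terms. This gives $|\frac d{dt}\|U\|_{H^k}^2|\le C_{k,T}\|U\|_{H^k}^2$. So $U$ is global and smooth.

**Analyticity.** We use the method of [LO]. By time reversal we may take $0\le t\le T$. Fix $k>\nu/2+2$ and $R>1$. For a function $0<\tau(t)\le1$, put
$$\lambda(n)=\min(|n|,R),\qquad \Lambda(n)=\langle n\rangle^ke^{\tau\lambda(n)},$$
$$y=\|\Lambda\hat U\|_{\ell^2},\qquad y_1=\|\lambda^{1/2}\Lambda\hat U\|_{\ell^2},\qquad \alpha=\sum_n\langle n\rangle e^{\tau\lambda(n)}|\hat U(n)|.$$
For $n=l+l'$ we have, uniformly in $R$,
$$|l|\,|\Lambda(n)-\Lambda(l)|\lesssim\begin{cases}|l'|e^{\tau\lambda(l')}\Lambda(l)\big(1+\tau\sqrt{\lambda(l)\lambda(n)}\big),&|l'|\le|l|/2,\\ |l|e^{\tau\lambda(l)}\Lambda(l'),&|l'|>|l|/2.\end{cases}$$
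In the first case we used that $\lambda(n)=\lambda(l)$ when $|l|\ge2R$. Commuting $\Lambda$ with multiplication by $U^2$ and using Young's inequality gives
$$\tfrac12(y^2)'\le(\tau'+C\alpha^2\tau)y_1^2+C\alpha^2y^2 .$$

Since $e^b\le1+be^b$, the Sobolev bounds give $\alpha\le K_T+C\tau y$. Choose $\tau=\tau_0e^{-C(K_T+1)^2t}$. While $C\tau y\le1$, we obtain $y\le y(0)e^{C(K_T+1)^2t}$, and hence $\tau y\le\tau_0y(0)$.

For small $\tau_0$, the value $y(0)$ is bounded uniformly in $R$ and $\tau_0$. So the bootstrap closes when $\tau_0$ is small enough. Letting $R\to\infty$ proves the theorem. ∎

## 8. Proof of Theorem 2

Let $v_a$ be an approximate solution of mKdV with residual $\mathcal R$. Let $v$ be the exact solution with $v(\tau)=v_a(\tau)$. The standard energy estimate for $y=\|v-v_a\|_{H^2}$ is
$$|y'|\le C(\|v_a\|_{W^{3,\infty}}+y)^2y+\|\mathcal R\|_{H^2}. \tag{8.1}$$
We use the rescaled, time-reversed solution
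$$u(t,x)=Nv(\tau-N^3t,-Nx). \tag{8.2}$$
For mKdV we take $j=0$. For KdV we take $j=1$, $\sigma=-1$, and $q=u_x+u^2$.

### Failure at $s=3/2$

The mechanism is dispersive focusing, as in [BS]. Choose a real Schwartz function $\varphi$ with Fourier support in $1\le|\xi|\le2$ and $\varphi^{(j)}(0)=1$. Fix an integer $n$, and set
$$v_a=\epsilon\, e^{-t\partial_x^3}\sum_{l=1}^n2^{-lj}\varphi(2^l\cdot),\qquad \epsilon=cN^{-1-j},\qquad \tau=N^3T.$$
By van der Corput's lemma, the piece of $u(0)$ at frequency $2^lN$ has supremum norm $\lesssim c(2^lN)^{-j-3/2}$. So $\|u(0)\|_{C^{j+3/2}}\lesssim c$, uniformly in $n$ and $N$. Choose $c$ small in terms of $A$.

We also have $\|v_a\|_{W^{3,\infty}}\lesssim_n\epsilon\langle t\rangle^{-1/2}$ and $\|\mathcal R\|_{H^2}\lesssim_n\epsilon^3\langle t\rangle^{-1}$. As $N\to\infty$, both $\epsilon^2\log\tau$ and $\epsilon^6\tau\log^2\tau$ tend to zero. So (8.1) gives $y(0)\lesssim_n\epsilon^3\log\tau=o(\epsilon)$.

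Thus $|\partial_x^ju(T,0)|\to cn$. When $j=1$ we also have $u(T,0)\to0$. Since $n$ is arbitrary, (a) holds for $s=3/2$, and hence for smaller $s$.

### Growth for KdV and defocusing mKdV

We use a modified scattering ansatz in the manner of [O]. Fix a real $b\in C_c^\infty((1,2))$, not identically zero. For $t\ge1$ and $x<0$ put $k=\sqrt{-x/3t}$ and
$$\varphi=\epsilon t^{-1/2}b(k)\exp\big(-2ik^3t-6i\sigma\epsilon^2kb(k)^2\log t\big),\qquad v_a=2\operatorname{Re}\Big(\varphi+\frac{\sigma\varphi^3}{4k^2}\Big).$$
Extend $v_a$ by zero.

The phase $-2k^3t$ has $x$-derivative $k$ and $t$-derivative $k^3$. Also $k_t=3k^2k_x$ and $3kk_x=-1/2t$. Hence, up to errors that are $O(\epsilon t^{-5/2}\log^2(2t))$ together with their $x$-derivatives,
$$(\partial_t+\partial_x^3)\varphi=-6i\sigma k|\varphi|^2\varphi,\qquad (\partial_t+\partial_x^3)\frac{\sigma\varphi^3}{4k^2}=-6i\sigma k\varphi^3,$$
$$2\sigma(v_a^3)_x=2\operatorname{Re}\big(6i\sigma k(|\varphi|^2\varphi+\varphi^3)\big).$$
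The leading terms cancel, and the support has length $O(t)$. So $\|\mathcal R\|_{H^2}\lesssim\epsilon t^{-7/4}$, while $\|v_a\|_{W^{l,\infty}}\lesssim_l\epsilon t^{-1/2}$ for every $l$.

For small fixed $\epsilon$, a backward bootstrap in (8.1) gives $y\lesssim\epsilon t^{-3/4}$ on $[1,\tau]$. At a fixed large time $t_0$, the norms $\|v\|_\infty$ and $\|v^2-v_x\|_\infty$ are therefore bounded below, uniformly in $\tau\ge t_0$.

Take $\tau=N^3T+t_0$ in (8.2). Then $\|u(0)\|_{C^{s+j}}\lesssim N^{s+j-1/2}T^{-1/2}$, and the relevant solution has size $\gtrsim N^{j+1}$ at time $T$. The choice $N=cT^{1/(2s+2j-1)}$ gives $\mathcal G(T)\gtrsim T^{\mathsf e}$.

### Growth for focusing mKdV

We let $n$ solitons of alternating polarity collide, a mechanism described in [SP]. Put $k_j=1+j/2n$ for $1\le j\le n$, and let
$$\mathsf B(z)=\prod_l\frac{z+k_l}{z-k_l},\qquad d_j=\operatorname{Res}_{k_j}\mathsf B,\qquad \mathsf A_{jl}=\frac{d_je^{k_jx-k_j^3t}}{k_j+k_l}.$$
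By the multisoliton formula [H], $u=2\operatorname{Im}\partial_x\log f$ is a Schwartz solution, where $f=\det(I+i\mathsf A)$.

Summing the residues of $\mathsf B(z)/((z+k_j)(z+k_l))$ shows that $\mathsf A(0,0)^2=I$. Hence
$$u(0,0)=\sum_jk_j\mathsf A_{jj}(0,0)=\tfrac12\sum_jd_j=\sum_jk_j\ge n.$$

Let $T\ge Kn\log n$, with $K$ a large absolute constant. We claim that each derivative of $u(T)$ is bounded uniformly in $n$ and $T$. Cauchy's determinant formula gives, at $t=T$,
$$f=\sum_{S\subset\{1,\dots,n\}}\pm i^{|S|}f_S,\qquad f_S=\exp\Big(\sum_{j\in S}(k_jx-k_j^3T)+\sum_{j\in S,\ l\notin S}L_{jl}\Big).$$
Here $L_{jl}=\log\frac{4n+j+l}{|j-l|}$. Note that $0<L_{jl}\lesssim\log n$ and $\sum_{l\ne j,j+1}|L_{j+1,l}-L_{jl}|\lesssim\log n$.

Allow $x$ to be complex, with $\operatorname{Re}x\le5T/2$. Replacing $j\in S$ by $j+1\notin S$ multiplies $|f_S|$ by at most $n^Ce^{-T/4n}\le1/n$. Each set of size $m$ is obtained from $\{1,\dots,m\}$ by such moves. The sets requiring $d$ moves correspond to partitions of $d$, so there are at most $2^d$ of them. The terms with $|S|=m$ therefore sum to $\pm i^mf_m(1+O(1/n))$, where $f_m=f_{\{1,\dots,m\}}$.

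Next, $f_m/f_{m-1}=e^{k_m(x-x_m)}$, where
$$x_m=k_m^2T-k_m^{-1}\Big(\sum_{l>m}L_{ml}-\sum_{l<m}L_{ml}\Big).$$
For large $K$ we have $x_{m+1}-x_m\ge T/n-C\log n\ge\log n$ and $x_n\le2.4\,T$.

Given a real $x_*$, choose $x_m$ nearest to it. On the disc $|x-x_*|\le\frac12$, as $n\to\infty$,
$$f=\pm i^{m-1}f_{m-1}\pm i^mf_m+o(|f_{m-1}|+|f_m|).$$
This remains true beyond $\operatorname{Re}x=5T/2$, because every ratio $|f_S/f_n|$ is nonincreasing in $\operatorname{Re}x$.

The arguments of the two main terms differ by $\pm\pi/2$, up to an error of at most $3/4$. So $|f|\asymp|f_{m'}|$ on the disc, where $f_{m'}$ is the larger main term at $x_*$. Thus $\log(f/f_{m'})$ is holomorphic with bounded real part, and its derivatives at $x_*$ are bounded. Since $\partial_x\log f_{m'}$ is a real constant, the claim follows.

Take $n=\lfloor T/(K\log T)\rfloor$. The solution $u(T-t,-x)$ has initial $C^s$ norm $O(1)$ and reaches height at least $n$ at time $T$. A fixed rescaling brings the initial norm below $A$. This proves (b).

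### Trigonometric polynomials

For $\nu\ge2$, the group $\omega\cdot\mathbb Z^\nu$ contains arbitrarily small $\delta>0$. Take one of the examples above with norm at most $A/2$. Periodize it with period $2\pi/\delta$, and truncate the Fourier series at sufficiently high order.

As $\delta\to0$, these data have $C^s$ norm at most $A$, are bounded in $C^2$, and converge locally uniformly to the example. Theorem 1(b) transfers the lower bounds. ∎

## References

[AKNS] M. Ablowitz, D. Kaup, A. Newell, H. Segur, *The inverse scattering transform—Fourier analysis for nonlinear problems*, Stud. Appl. Math. 53 (1974).

[BDGL] I. Binder, D. Damanik, M. Goldstein, M. Lukić, *Almost periodicity in time of solutions of the KdV equation*, Duke Math. J. 167 (2018).

[BS] J. Bona, J.-C. Saut, *Dispersive blowup of solutions of generalized Korteweg–de Vries equations*, J. Differential Equations 103 (1993).

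[CKV] A. Chapouto, R. Killip, M. Vişan, *Bounded solutions of KdV: uniqueness and the loss of almost periodicity*, Duke Math. J. 173 (2024).

[DG] D. Damanik, M. Goldstein, *On the existence and uniqueness of global solutions for the KdV equation with quasi-periodic initial data*, J. Amer. Math. Soc. 29 (2016).

[DLX] D. Damanik, Y. Li, F. Xu, *Local existence and uniqueness of spatially quasi-periodic solutions to the generalized KdV equation*, arXiv:2110.11263.

[GS] F. Gesztesy, B. Simon, *The xi function*, Acta Math. 176 (1996).

[H] R. Hirota, *Exact solution of the modified Korteweg–de Vries equation for multiple collisions of solitons*, J. Phys. Soc. Japan 33 (1972).

[Kl] F. Klaus, *Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\mathbb R)$*, arXiv:2609.29147.

[Ko] S. Kotani, *Construction of KdV flow: a unified approach*, Peking Math. J. 6 (2023).

[KV] R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).

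[KWXZ] S. Kotani, Y. Wang, J. Xu, S. Zhang, *Global flows for the cubic nonlinear Schrödinger equation without decay assumptions*, arXiv:2609.23324.

[LL] L. Li, M. Lukić, *Almost periodic solutions of the defocusing mKdV equation*, arXiv:2608.25283.

[LO] C. D. Levermore, M. Oliver, *Analyticity of solutions for a generalized Euler equation*, J. Differential Equations 133 (1997).

[O] T. Ozawa, *Long range scattering for nonlinear Schrödinger equations in one space dimension*, Comm. Math. Phys. 139 (1991).

[P] H. Papenburg, *Local wellposedness of dispersive equations with quasi-periodic initial data*, arXiv:2402.14329.

[S] R. Schippa, *Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data*, arXiv:2608.09470.

[SP] A. Slunyaev, E. Pelinovsky, *Role of multiple soliton interactions in the generation of rogue waves: the modified Korteweg–de Vries framework*, Phys. Rev. Lett. 117 (2016).

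[T] K. Tsugawa, *Local well-posedness of the KdV equation with quasi periodic initial data*, arXiv:1110.0046.

[Z] S. Zhang, *Asymptotics of Titchmarsh–Weyl functions near the real axis and an application to the KdV hierarchy*, arXiv:2608.06034.

[Zh] J. Zhao, *Local well-posedness for dispersive equations with bounded data*, arXiv:2409.04706.
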